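# Affine space curves and the cone over Macaulay's quartic are set-theoretic complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every curve in affine three-space over an algebraically closed field, with arbitrary singularities, is the zero set of two polynomials. The same holds locally in every excellent three-dimensional regular local ring with algebraically closed residue field. We also prove that the ideal of Macaulay's quartic $(s^4,s^3t,st^3,t^4)$ has arithmetic rank two over algebraically closed fields of characteristic zero.

## 1. Introduction

The *arithmetic rank* $\operatorname{ara}I$ of an ideal is the least number of elements that generate it up to radical. Jeffries, Pandey, Singh and Walther [JPSW] compute it for determinantal nullcones, where the equations are easy to find and the work lies in the lower bound. They recall that some innocuous-looking examples have resisted computation for over sixty years. We settle two classical problems of this kind by constructing equations.

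**Affine space curves.** By a *curve* we mean a closed subset of pure dimension one. Is every curve in $\mathbb A^3$ the intersection of two surfaces? Three surfaces suffice, by Storch [St] and Eisenbud–Evans [EE]. Two were known to suffice in the following cases:

- local complete intersections (Ferrand [Fe] and Szpiro [Sz]; see Mohan Kumar [MK] for $\mathbb A^n$);
- all curves in positive characteristic (Cowsik–Nori [CN]);
- special families in characteristic zero, such as monomial curves (Bresinsky [Br]) and certain analytic branches (Moh [Mo]).

The general problem in characteristic zero is recorded as open in [GP]. Two older notes announce answers: arXiv:math/0703595 a negative one, and arXiv:1707.07982 a positive one for formal branches. We use neither, and Theorem A contradicts the first.

**Theorem A.** *Let $k$ be an algebraically closed field.*

1. *Every curve in $\mathbb A^3_k$ is the zero set of two polynomials.*
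2. *Suppose $\operatorname{char}k\ne2$. A curve with components $C_i$ on a smooth affine threefold $X$ is the zero set of two functions if and only if $\sum m_i[C_i]=0$ in $CH^2(X)$ for some positive integers $m_i$.*

**Theorem B.** *In an excellent regular local ring of dimension three with algebraically closed residue field, every ideal of height two has arithmetic rank two.*

Theorem B covers $\mathbb C[[x,y,z]]$, convergent power series, and mixed characteristic.

Theorem A determines the arithmetic rank of every proper ideal of $k[x,y,z]$. It is the largest height of a minimal prime, and hence equals the local cohomological dimension. If there is an isolated point, this follows from [St, EE]. Otherwise use $V(h)\cup V(f,g)=V(hf,hg)$.

**Macaulay's quartic.** For $d\ge4$, let $I_d\subset k[w,x,y,z]$ be the ideal of the smooth rational curve $(s^d:s^{d-1}t:st^{d-1}:t^d)$. Hartshorne [Ha] proved that $\operatorname{ara}I_d=2$ in positive characteristic. In characteristic zero it was not known whether $\operatorname{ara}I_4$ is $2$ or $3$. The known results restrict the shape of two hypothetical homogeneous equations [Th, HH, HP].

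**Theorem C.** *If $k$ is algebraically closed of characteristic zero, then $\operatorname{ara}I_d=2$ for every $d\ge4$.*

The two polynomials in Theorem C cut out the affine cone in $\mathbb A^4$. We do not obtain homogeneous equations, so the question about two surfaces in $\mathbb P^3$ remains open. We also do not treat curves in $\mathbb A^n$ for $n\ge4$, or fields that are not algebraically closed.

**Method.** Given a divisor on a plane curve, we attach lines to the curve and smooth the new nodes at carefully chosen rates. The divisor then becomes a complete intersection (§2). This turns local equations for the strict transform of a space curve into equations for the curve itself, and allows induction on blow-ups (§§3–4). A second use of the same smoothing gives Theorem C (§5). The idea of twisting by components of a degenerate fibre comes from limit linear series [EH] and twisted canonical divisors [FP].

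## 2. Smoothing a plane curve with lines attached

Let $(A,\mathfrak m,k)$ be a henselian Noetherian local ring with $k$ algebraically closed. Write $H$ for the hyperplane class.

**The curve.** Let $\Gamma=\Gamma_0\cup\dots\cup\Gamma_r\subset\mathbb P^2_k$, where $\Gamma_0$ is an integral curve and $\Gamma_1,\dots,\Gamma_r$ are lines. Assume that any two components meet transversally at smooth points, and that no three meet. The curve $\Gamma_0$ may be arbitrarily singular elsewhere.

A point of $\Gamma_i\cap\Gamma_j$ with $i<j$ is a *crossing of type $(i,j)$*. For each $j\ge1$ we *mark* one crossing $q_j$ of type $(0,j)$, and we assume
$$H^1(\Gamma_0,\mathcal O(q_1+\dots+q_r))=0.$$
Let $\mathcal N$ be the set of crossings, and $\mathcal N'$ the set of unmarked ones.

**The weights.** Suppose given integers $\eta_0,\dots,\eta_r$, positive integers $e,\nu,c_q,\nu_q$ for $q\in\mathcal N$, and an effective Cartier divisor $Z_0$ on $\Gamma_0$ disjoint from $\mathcal N$. On $\Gamma_h$ put
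$$\Delta_h=\sum_{q\text{ of type }(h,\cdot)}c_q\,q\;-\sum_{q\text{ of type }(\cdot,h)}c_q\,q .$$
We require:

- **(W1)** $\eta_i-\eta_j=c_q\nu_q$ and $\nu\le\nu_q<2\nu$, for $q$ of type $(i,j)$.
- **(W2)** $c_q\ne0$ in $k$, for unmarked $q$.
- **(W3)** $c_q=c_{q_j}-1$, for unmarked $q$ of type $(0,j)$.
- **(W4)** $eH+\Delta_0\sim Z_0$ on $\Gamma_0$, and $\deg\Delta_j=-e$ for $j\ge1$.

To arrange (W1), it suffices that the *slopes* $(\eta_i-\eta_j)/c_q$ be positive, with the largest less than twice the smallest. One then multiplies all $\eta_h$ by a common denominator and takes $\nu=\min\nu_q$.

**The family.** Lift equations of the $\Gamma_h$ to forms $\ell_h$ over $A$. Choose a linear form $\lambda$ vanishing at no crossing. Near the crossings we regard forms as functions by setting $\lambda=1$. Put
$$L_0=\ell_0,\qquad L_j=\ell_j+b_j\lambda\quad(1\le j\le r).$$
Let $T_1$ be an affine étale neighbourhood of the origin $0$ of the closed fibre of $\operatorname{Spec}A[b_1,\dots,b_r]$. Choose it so that each $V(L_i,L_j)$ is a disjoint union of sections $\tilde q$ extending the crossings. Put
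$$T=T_1\times\mathbb G_m^{\mathcal N'}\times\mathbb A^1,$$
with coordinates $a_q$ and $\varepsilon$ on the last two factors. Set $a_q=1$ for marked $q$. Let $\bar T=V(\mathfrak m,\varepsilon)\subset T$, and let $T_0\subset\bar T$ be the torus over $0\in T_1$. We freely replace $T$ by an open neighbourhood of $T_0$.

Suppose given a form $\mathcal F$ over $T$, and a relative effective Cartier divisor $\mathcal Z$ on $\mathcal X=V(\mathcal F)\subset\mathbb P^2_T$, such that:

- **(F1)** $\mathcal F\equiv L_0\cdots L_r \pmod{\varepsilon^\nu}$.
- **(F2)** $\mathcal F(\tilde q)\equiv-u_qa_q\varepsilon^{\nu_q}\pmod{\varepsilon^{\nu_q+1}}$, where $u_q$ is a unit on $T_1$.
- **(F3)** Over $\bar T$, the divisor $\mathcal Z$ equals $Z_0\times\bar T$.

By (F1) we may assume that $\mathcal X$ is flat over $T$.

**Proposition 2.1.** *There are a point $\tau\in T(A)$ with $\varepsilon(\tau)\in A^\times$ and a form $G$ of degree $e$ over $A$ such that $\mathcal Z_\tau=V(\mathcal F_\tau,G)$ as schemes. If $\Gamma_0$ is smooth, then $\mathcal X_\tau$ can be taken smooth over $A$.*

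*Proof.* **Step 1: equations at the crossings.** Let $q$ have type $(i,j)$, and put $x=L_i$ and $y=\prod_{h\ne i}L_h$. After shrinking $T_1$, the section $\tilde q$ has an affine neighbourhood $O_q\subset\mathbb P^2_{T_1}$ on which $\tilde q=V(x,y)$, and on which $\lambda$ and the $L_h$ with $h\ne i,j$ are units. By (F1), over $O_q$ we can write
$$\mathcal F=xy-\varepsilon^\nu(\alpha x+\beta y)+\mathcal F(\tilde q).$$
Put $x_q=x-\varepsilon^\nu\beta$ and $y_q=y-\varepsilon^\nu\alpha$. Since $\nu_q<2\nu$, condition (F2) gives
$$\mathcal F=x_qy_q-\varepsilon^{\nu_q}v_q,\qquad v_q\equiv u_qa_q\pmod\varepsilon. \tag{1}$$

**Step 2: the twist.** Define an invertible submodule $\mathcal J\subset\mathcal O_{\mathcal X}[1/\varepsilon]$ by the following local generators:

- $1$, where $\varepsilon\ne0$;
- $\sigma_h=\varepsilon^{\eta_h}$, where all $L_{h'}$ with $h'\ne h$ are nonzero;
- $\sigma_q=\varepsilon^{\eta_j}x_q^{c_q}$, on the part of $\mathcal X$ over $O_q$ where $v_q\ne0$, for $q$ of type $(i,j)$.

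These open sets cover $\mathcal X$, and all the generators are units where $\varepsilon\ne0$. A point with $\varepsilon=0$ that lies in two of the open sets lies on exactly one $V(L_h)$. Compatibility at such a point follows from (1) and (W1), which give
$$\sigma_q=x_q^{c_q}\sigma_j,\qquad \sigma_q=(v_q/y_q)^{c_q}\sigma_i. \tag{2}$$
Put $\mathcal M=\mathcal O_{\mathcal X}(eH-\mathcal Z)\otimes\mathcal J$.

**Step 3: a fibre on which $\mathcal M$ is trivial.** Consider a point of $\bar T$ centred on $T_0$, with values in $k$ or in $k[\delta]/(\delta^2)$. The corresponding curve is the union of the $V(L_h)$, glued transversally along the $\tilde q$. By (2), division by $\sigma_h$ identifies the restriction of $\mathcal M$ to $V(L_h)$ with
$$M_h=\mathcal O(eH-Z_0+\tilde\Delta_h).$$
Here $\tilde\Delta_h$ is $\Delta_h$ with each $q$ replaced by $\tilde q$, and $Z_0$ is omitted if $h\ge1$. These line bundles do not depend on the $a_q$. Again by (2), a trivialization of $\mathcal M$ is a tuple of generators $s_h$ of the $M_h$ satisfying
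$$(y^{c_q}s_i)(\tilde q)=(u_qa_q)^{c_q}\,(x^{-c_q}s_j)(\tilde q)\qquad\text{for all }q\text{ of type }(i,j). \tag{3}$$

At $k$-points of $T_0$, every $M_h$ is trivial by (W4). Choose generators $s_h$; both sides of (3) are then nonzero. Rescale $s_1,\dots,s_r$ so that (3) holds at the marked crossings. At each unmarked crossing, solve (3) for $a_q\in k^\times$. This gives $\tau_0\in T_0(k)$ with $\mathcal M_{\tau_0}\cong\mathcal O_\Gamma$.

**Step 4: transversality.** Let $g_0=h^1(\mathcal O_{\Gamma_0})$. Then
$$g:=h^1(\mathcal O_\Gamma)=g_0+|\mathcal N|-r,\qquad \dim\bar T=|\mathcal N|.$$
By cohomology and base change, near $\tau_0$ the cohomology of $\mathcal M$ is computed, after any base change, by a complex $\theta:\mathcal O_T\to\mathcal O_T^{\,g}$ with $\theta(\tau_0)=0$. Put $T'=V(\theta)$. Over $T'$ the trivializing section of $\mathcal M_{\tau_0}$ extends. Hence $\mathcal M$ is trivial over $T'$, after shrinking around $\tau_0$.

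Let $(\dot b,\dot a)$ be a tangent vector to $T'\cap\bar T$ at $\tau_0$. Then $\mathcal M$ is trivial on the corresponding curve over $k[\delta]/(\delta^2)$. By (W3),
$$\tilde\Delta_0=\sum_j\big((c_{q_j}-1)\operatorname{div}L_j+\tilde q_j\big).$$
So the triviality of $M_0$ says that $\sum\tilde q_j-\sum q_j$ is the divisor of a function $1+\delta\varphi$. Near $q_j$ this divisor has equation $1+\delta\dot b_j/\ell_j$. Thus $\varphi\in H^0(\Gamma_0,\mathcal O(\sum q_j))$, and $\varphi$ has polar part $\dot b_j/\ell_j$ at $q_j$. It follows that $\dot b$ lies in a vector space of dimension
$$h^0\big(\mathcal O(\textstyle\sum q_j)\big)-1=r-g_0.$$

Now suppose $\dot b=0$. After an overall scaling, the generators in (3) have the form $(1+t_h\delta)s_h$ with $t_h\in k$. The marked crossings force all $t_h$ to be equal. The unmarked crossings then give $c_q\dot a_q=0$, so $\dot a=0$ by (W2).

The tangent space therefore has dimension at most $r-g_0=\dim\bar T-g$. So the $g$ components of $\theta$ have independent differentials on $\bar T$ at $\tau_0$. By the Jacobian criterion, $T'$ is smooth over $A[\varepsilon]$ near $\tau_0$.

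**Step 5: conclusion.** Smooth maps are open, so every neighbourhood of $\tau_0$ in the closed fibre of $T'$ contains a $k$-point with $\varepsilon\ne0$. By Hensel's lemma it lifts to $\tau\in T'(A)$. Since $\varepsilon(\tau)$ is a unit, $\mathcal J_\tau$ is trivial. Hence $\mathcal Z_\tau$ is the zero scheme of a section of $\mathcal O_{\mathcal X_\tau}(e)$. This section lifts to a form $G$, because $H^1(\mathbb P^2_A,\mathcal O(i))=0$ for all $i$.

Finally, suppose $\Gamma_0$ is smooth. The non-smooth locus of $\mathcal X\to T$ is proper over $T$, and meets the fibre over $\tau_0$ only at the crossings. Near a crossing, $dx_q,dy_q$ is a basis of the relative differentials of the plane. By (1), on the non-smooth locus we have $x_q,y_q\in(\varepsilon^{\nu_q})$, and hence $\varepsilon^{\nu_q}=0$ near the crossing. So near $\tau_0$, every fibre with $\varepsilon\ne0$ is smooth. ∎

## 3. Finite subschemes of the plane over a local ring

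Let $(A,\mathfrak m,k)$ be a complete Noetherian local ring with $k$ algebraically closed. For $p\in\mathbb P^2(k)$, write $\widehat{\mathcal O}_p\cong A[[u,v]]$ for the completed local ring of $\mathbb P^2_A$ at $p$.

**Theorem 3.1.** *Let $P\subset\mathbb P^2(k)$ be finite and nonempty. For each $p\in P$, let $f_p,g_p\in\widehat{\mathcal O}_p$ reduce to a system of parameters of $k[[u,v]]$. Then there are $m\ge1$ and forms $F,G$ of positive degree over $A$ such that the closed fibre of $V(F,G)$ has support $P$, and in each $\widehat{\mathcal O}_p$,*
$$(F,g_p^2)=(f_p,g_p^2),\qquad (F,G)=(F,g_p^m).$$

*Proof.* The ideals $(f_p,g_p)$ and $(f_p,g_p^2)$ define closed subschemes $Z\subset Z'\subset\mathbb P^2_A$. They are finite over $A$ by completeness, and flat because the equations form regular sequences on the closed fibre. Bars denote closed fibres. Let $l$ be the length of $\bar Z$. Let $\kappa$ be the characteristic of $k$ if this is positive, and $\kappa=1$ otherwise.

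**The curve $\Gamma_0$.** Choose a prime $d>l\kappa$ so large that $\mathcal I_{\bar Z'}(d-1)$ is globally generated and $H^1(\mathcal I_{\bar Z'}(i))=0$ for $i\ge d$. For such $i$, the map $H^0(\mathcal O(i))\to H^0(\mathcal O_{Z'}(i))$ is a surjection of free $A$-modules. So forms of degree $i$ vanishing on $\bar Z'$ lift to forms vanishing on $Z'$.

The linear system $|\mathcal I_{\bar Z'}(d)|$ embeds $\mathbb P^2_k\setminus P$. By Bertini's theorem, its general member $\Gamma_0$ is integral. Lift its equation to a form $\ell_0$ vanishing on $Z'$. The sheaf $\mathcal I_{Z'}/\mathcal I_Z^2$ is an invertible $\mathcal O_Z$-module, with local generator $f_p$. Since $\Gamma_0$ is general, $\ell_0$ also generates it. By Nakayama's lemma, $\bar Z$ is then the Cartier divisor on $\Gamma_0$ with local equations $g_p$.

**The weights.** Choose an odd $r$ so large that every line bundle of degree $r$ on $\Gamma_0$ is very ample and has $H^1=0$. For $1\le i<j\le r$, and for $1\le j\le r$ respectively, put
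$$s_{ij}=10\kappa(j-i)+(-1)^{i+j},\qquad s_j=\sum_{1\le i<j}s_{ij}-\sum_{j<i\le r}s_{ji}.$$
Then $\sum s_j=0$. Since $j-1\equiv r-j\pmod 2$, the alternating terms in $s_j$ cancel, so $\kappa\mid s_j$.

Choose a large integer $\beta$ such that $e=d\beta+1$ is divisible by $l\kappa$. Put $m=e(d+r)/l$. We will use the weights
$$c_q=\begin{cases}d\,s_{ij}&\text{if $q$ has type $(i,j)$ with $i\ge1$},\\ \beta-s_j&\text{if $q$ is unmarked of type $(0,j)$},\\ \beta-s_j+1&\text{if }q=q_j.\end{cases}$$
These satisfy (W2) and (W3). Take $\eta_0=\beta$ and $\eta_j=-10\kappa dj$. The slopes between two lines lie in $[10/11,\,10/9]$, and the other slopes tend to $1$ as $\beta\to\infty$. So (W1) can be arranged.

**The lines.** The divisor $m\bar Z-(e+r\beta)H$ on $\Gamma_0$ has degree $e(d+r)-(e+r\beta)d=r$, so it is very ample. Hence
$$m\bar Z\sim(e+r\beta)H+q_1+\dots+q_r,$$
where the $q_j$ are distinct smooth points that can be chosen outside any given finite set.

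The lines that miss $P$ and are transversal to $\Gamma_0$ form a dense open subset of the dual plane. Its complement contains only finitely many pencils. We may therefore assume that a general line through each $q_j$ belongs to this subset. Choose such lines $\Gamma_j\ni q_j$ successively, each avoiding the other $q_h$ and all earlier crossings. This gives a curve $\Gamma$ as in §2. We have
$$\deg\Delta_j=-d(\beta-s_j)-1-ds_j=-e,\qquad \Delta_0\sim r\beta H+\textstyle\sum q_j.$$
So (W4) holds with $Z_0=m\bar Z$.

**The family.** For each crossing $q$, some form of degree $d+r$ over $k$ vanishes on $\bar Z'$ and at every crossing except $q$.

- If $q$ has type $(i,j)$ with $i\ge1$, take $\lambda^2\prod_{h\ne i,j}\bar\ell_h$.
- If $q$ has type $(0,j)$, take $\psi\prod_{h\ne0,j}\bar\ell_h$, where $\psi\in H^0(\mathcal I_{\bar Z'}(d+1))$ vanishes at all points of $\Gamma_0\cap\Gamma_j$ except $q$. Such a $\psi$ exists, because $H^1(\mathcal I_{\bar Z'}(d))=0$ makes restriction to $H^0(\mathcal O_{\Gamma_j}(d+1))$ surjective.

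By Nakayama's lemma, after shrinking $T_1$ there are forms $\phi_q$ of degree $d+r$ over $T_1$ that vanish on $Z'$ and satisfy $\phi_q(\tilde q')=\delta_{qq'}$. Put
$$\mathcal F=L_0\cdots L_r-\sum_{q\in\mathcal N}a_q\varepsilon^{\nu_q}\phi_q .$$
Then (F1) and (F2) hold.

The form $\mathcal F$ vanishes on $Z'\times_AT$. It generates $\mathcal I_{Z'}/\mathcal I_Z^2$ over $T_0$, and hence over $T$ after shrinking. So $Z\times_AT$ is locally principal in $\mathcal X$. It is finite in each fibre, and the fibres are Cohen–Macaulay curves, so it is a relative Cartier divisor. Let $\mathcal Z$ be $m$ times this divisor. Then (F3) holds.

Apply Proposition 2.1 and put $F=\mathcal F_\tau$. The equality $(F)+(f_p,g_p)^2=(f_p,g_p^2)$ gives $(F,g_p^2)=(f_p,g_p^2)$ by Nakayama's lemma. The equality $V(F,G)=\mathcal Z_\tau$ gives the other assertions. ∎

## 4. Curves in threefolds

Let $S$ be a regular ring. The *cycle* of an ideal $J$ whose minimal primes have height two is $\sum\operatorname{length}(S/J)_{\mathfrak p}\,[\mathfrak p]$, summed over these primes.

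Let $\gamma=\sum m_i[\mathfrak p_i]$ be a nonzero cycle, with distinct height two primes $\mathfrak p_i$ and all $m_i>0$. Put $I=\bigcap\mathfrak p_i$. For $f\in I$ define
$$J_\gamma(f)=\{h\in S:\ h\in((f)+\mathfrak p_i^{m_i})S_{\mathfrak p_i}\text{ for all }i\}.$$
The cycle of $J_\gamma(f)$ is at least $\gamma$. It equals $\gamma$ if $f\notin\mathfrak p_i^2S_{\mathfrak p_i}$ for all $i$.

If $S$ is excellent, this construction commutes with passage to a completed local ring $\widehat S$, where each minimal prime of $\mathfrak p_i\widehat S$ is given multiplicity $m_i$. Indeed, $\mathfrak p_i\widehat S$ is radical. By flatness, $J_\gamma(f)\widehat S$ therefore has no embedded primes and has the required localizations.

**Proposition 4.1.** *Let $(R,\mathfrak m,k)$ be a complete regular local ring of dimension three with $k$ algebraically closed, and let $\gamma$ be as above. There are $N\ge1$ and $f,g\in R$ such that $(f,g)$ has height two and cycle $N\gamma$, and $f\notin\mathfrak p_i^2R_{\mathfrak p_i}$ for all $i$.*

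Replacing $g$ by a power replaces $N$ by any multiple.

*Proof.* Let $C=\operatorname{Spec}R/I$. Let $\delta(C)$ be the colength of $R/I$ in its normalization, which is finite. We use induction on $\delta(C)$. If $\delta(C)=0$, then $C$ is regular, $I=(f,h)$, and we take $g=h^{m_1}$.

Otherwise let $\mathfrak m=(x_0,x_1,x_2)$, and let $B\subset\mathbb P^2_R$ be the blow-up of $\mathfrak m$. Its closed fibre is all of $\mathbb P^2_k$. The strict transform $C'$ of $C$ is reduced, and is finite and birational over $C$. It differs from $C$, because the maximal ideal of $R/I$ is not invertible.

Since $R$ is complete, $C'$ is a disjoint union of complete local schemes $C'_p$, indexed by a finite set $P\subset\mathbb P^2(k)$. We have $\sum\delta(C'_p)<\delta(C)$. Each $C'_p$ is a curve in the three-dimensional complete regular local ring $R_p=\widehat{\mathcal O}_{B,p}$. The components of $C'$ correspond to those of $C$, and we give them the same multiplicities. By induction we obtain $f_p,g_p\in R_p$, with a common value of $N$.

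Lift $f_p,g_p$ to $\widehat{\mathcal O}_{\mathbb P^2_R,p}$. Modulo $\mathfrak m$ they form a system of parameters, because $C'$ is finite over $R$. Apply Theorem 3.1 with $A=R$, and put
$$f=F(x_0,x_1,x_2),\qquad g=G(x_0,x_1,x_2).$$

The scheme $Y=V(F,G)\cap B$ is proper over $R$ with finite closed fibre, so it is finite. Hence
$$Y=\coprod_{p\in P}\operatorname{Spec}R_p/(F,g_p^m).$$
Since $(F,g_p)=(f_p,g_p)$, the support of $Y$ is $C'$.

Let $\mathfrak p_i'\subset R_p$ be the prime corresponding to $\mathfrak p_i$. Since $f_p\in(F,g_p^2)$, the element $F$ does not lie in the square of the maximal ideal of $(R_p)_{\mathfrak p'_i}$. Thus $(R_p/F)_{\mathfrak p_i'}$ is a discrete valuation ring, in which $g_p$ has order $Nm_i$. So $Y$ has multiplicity $mNm_i$ along this component.

Away from the closed point, the blow-up identifies $Y$ with $V(f,g)$, and identifies $F$ with $f$ up to a unit. Hence $(f,g)$ has height two and cycle $mN\gamma$, and $f\notin\mathfrak p_i^2R_{\mathfrak p_i}$. ∎

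To descend from the completion we must perturb $f$.

**Lemma 4.2.** *Let $f,g,t$ be a regular sequence in a regular local ring $R$, and let $\gamma$ be the cycle of $(f,g)$. Suppose that $f'\in\sqrt{(f,g)}$, that $g'\in J_\gamma(f')$, and that $(f',g',t)=(f,g,t)$. Then $J_\gamma(f')=(f',g')$.*

*Proof.* The sequence $f',g',t$ is regular. Since $(f',g')\subset J_\gamma(f')$, the cycle $\gamma'$ of $(f',g')$ is at least $\gamma$. For each minimal prime $\mathfrak n$ of $(f,g,t)$, the associativity formula for multiplicities gives
$$\sum_{\mathfrak q\subset\mathfrak n}\gamma'_{\mathfrak q}\operatorname{length}\frac{R_{\mathfrak n}}{(\mathfrak q,t)}=\operatorname{length}\frac{R_{\mathfrak n}}{(f,g,t)}=\sum_{\mathfrak q\subset\mathfrak n}\gamma_{\mathfrak q}\operatorname{length}\frac{R_{\mathfrak n}}{(\mathfrak q,t)}.$$
Every minimal prime $\mathfrak q$ of $(f',g')$ lies in some such $\mathfrak n$, namely any minimal prime of $(\mathfrak q,t)$. So $\gamma'=\gamma$. The unmixed ideals $(f',g')\subset J_\gamma(f')$ therefore have the same cycle, and are equal. ∎

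**Proposition 4.3.** *Let $(R,\mathfrak m)$ be as in Theorem B, and let $\gamma$ and $I$ be as above. For every sufficiently divisible $N$ there are $f\in I$ and $M\ge1$ such that $J_{N\gamma}(f')$ is generated by two elements for all $f'\in f+\mathfrak m^MI$.*

*Proof.* We may assume $R$ complete, since $I$ is dense in $I\widehat R$ and completion preserves numbers of generators. Take $f,g$ from Proposition 4.1, so that $(f,g)=J_{N\gamma}(f)$.

Choose $t\in\mathfrak m$ outside all $\mathfrak p_i$, and put $\mathfrak b=\prod\mathfrak p_i^{Nm_i}$. Then $J_{N\gamma}(f)=((f)+\mathfrak b):t^\infty$. So $t^ag\equiv vf\pmod{\mathfrak b}$ for some $a\ge0$ and $v\in R$.

The ideal $\mathfrak c=\mathfrak b\cap\mathfrak m(f,g)$ has radical $I$, so $(t^{a+1})+\mathfrak c$ contains some $\mathfrak m^M$. Given $f'\in f+\mathfrak m^MI$, write $f'=f+t^{a+1}h+c$ with $c\in\mathfrak c$, and put $g'=g+tvh$. Then $t^ag'\equiv vf'\pmod{\mathfrak b}$, so $g'\in J_{N\gamma}(f')$. By Nakayama's lemma, $(f',g',t)=(f+c,g,t)=(f,g,t)$. Now apply Lemma 4.2. ∎

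Since $J_{N\gamma}(f)$ has radical $I$, **Theorem B follows.**

For the global statements we use three known results. Let $S$ be the coordinate ring of a smooth affine variety over $k$, and $J\subset S$ a local complete intersection ideal of height two.

- **(Serre [Se].)** If $\det(J/J^2)$ is trivial, then $J$ is a quotient of a projective module $E$ of rank two. The determinant of $E$ is trivial, and $c_2(E)$ is the class of the cycle of $J$. Triviality of $\det(J/J^2)$ may be checked on the affine scheme $V(J)_{\rm red}$.
- **(Ferrand [Fe], Szpiro [Sz].)** If $\dim S/J=1$, there is a local complete intersection ideal $J'$ whose cycle is twice that of $J$, with $\det(J'/J'^2)$ trivial. One takes $J'/J^2$ to be the kernel of a surjection $J/J^2\to\det(J/J^2)^{-1}$.
- **(Asok–Fasel [AF].)** On a smooth affine threefold over an algebraically closed field of characteristic $\ne2$, vector bundles of rank two are determined by their Chern classes in the Chow ring.

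*Proof of Theorem A.* Let $X=\operatorname{Spec}S$ be a smooth affine threefold and $C\subset X$ a curve with radical ideal $I$. Let $\gamma=\sum m_i[C_i]$ with all $m_i>0$.

Apply Proposition 4.3 at the finitely many singular points of $C$, with common $N$ and $M$. Let $\mathfrak a$ be the product of the $M$th powers of their maximal ideals. By the Chinese remainder theorem, there is $f_0\in I$ such that $J_{N\gamma}(f)$ is generated by two elements at each singular point, for every $f\in f_0+\mathfrak aI$.

Let $h_1,\dots,h_n$ generate $\mathfrak aI$. They generate the rank two conormal bundle on $C_{\rm reg}$. So the pairs $(x,b)\in C_{\rm reg}\times\mathbb A^n$ for which $f_0+\sum b_ih_i$ vanishes in the conormal space at $x$ form a set of dimension $n-1$. For general $b$, the function $f=f_0+\sum b_ih_i$ therefore has no such point $x$.

At a smooth point of $C$ lying on $C_i$ we then have $I=(f,h)$ and $J_{N\gamma}(f)=(f,h^{Nm_i})$ locally. Thus $J_{N\gamma}(f)$ is a local complete intersection with cycle $N\gamma$.

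By the results of Ferrand and Serre, some ideal with radical $I$ is a quotient of a rank two projective module $E$ with $c_1(E)=0$ and $c_2(E)=2N\gamma$. If $X=\mathbb A^3$, then $E$ is free by the Quillen–Suslin theorem. If $\gamma=0$ in $CH^2(X)$ and $\operatorname{char}k\ne2$, then $E$ is free by Asok–Fasel. In either case $C$ is the zero set of two functions.

Conversely, if $C=V(f,g)$, the cycle of $(f,g)$ is positive on each $C_i$. It is the divisor of $g$ on $V(f)$, so it is rationally equivalent to zero. ∎

## 5. The cone over Macaulay's curve

Let $k$ be algebraically closed of characteristic zero. Put $n=d-1$, $R=k[w,x,y,z]$, $I=I_d$ and $V=V(I)\subset\mathbb A^4$. On $V$ we have $(w,x,y,z)=(s^d,s^nt,st^n,t^d)$. Put
$$\xi=w^{n-1}y-x^n,\qquad\zeta=w^nz-x^d.$$
Then $I=(\xi,\zeta):w^\infty$ and $(R/I)_x=k[w^{\pm1},x^{\pm1}]$.

Let $A\subset k[[w]]$ be the henselization of $k[w]$ at $(w)$, and $K$ its fraction field. We first cut out $V$ by two equations over $A$, and then pass to polynomials.

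### 5.1. A plane curve over $A$

Use coordinates $(W:X:Y)$ on $\mathbb P^2$.

**Lemma 5.1.** *There is a form $\Phi=W\Psi+X^n(\alpha X+\beta Y)$ of degree $d$ over $A$, with $\beta$ and $\Psi(0,0,1)$ units, having the following properties. The curve $D=V(\Phi)$ is smooth over $A$ and contains the sections $o=(0:0:1)$ and $p=(w^n:w:1)$. For some $N\ge1$,*
$$mp+Nn\,o\sim NdH\quad\text{on }D,\qquad\text{where }m=N(d^2-n).$$

*Proof.* We apply §2 with $\Gamma_0=V(W)$ and $r=n$ general lines, which miss $o$. All crossings on $\Gamma_0$ are marked. There is one crossing of each type, so we index the weights by type.

Take $M$ large, and then $e=Nd$ much larger. For $1\le j<n$ and $1\le i<j$, put
$$c_{ij}=3(j-i),\qquad c_{0j}=e+3M+2j,\qquad c_{jn}=3M+2j+3\sum_{h=1}^{n-1}(j-h).$$
Put $c_{0n}=e-\sum_{j=1}^{n-1}c_{jn}$. Then $\deg\Delta_j=-e$ for $1\le j\le n$, and so $\deg\Delta_0=ne$. Thus (W2)–(W4) hold with $Z_0=ed\cdot o$.

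Take $\eta_0=e+3M$, $\eta_j=-2j$ for $1\le j<n$, and $\eta_n=-2M$. The slopes are:

- exactly $1$, for type $(0,j)$ with $j<n$;
- slightly larger than $1$, for type $(0,n)$;
- equal or close to $2/3$, for all other types.

Clearing denominators gives (W1). We get $\nu_{q_j}=\mu$ for all $j<n$, while $\nu_{q_n}=\mu'>\mu$ and $\nu_q<\mu$ for unmarked $q$.

Writing $(i,j)$ for the type of $q$, put
$$\Psi=L_1\cdots L_n-\sum_{q\in\mathcal N'}a_q\varepsilon^{\nu_q}\lambda^2\prod_{h\ne0,i,j}L_h,\qquad u=\varepsilon^\mu L_n(0,w,1)+\varepsilon^{\mu'}w,$$
$$\mathcal F=W\Psi-\Psi(uw^n,w,1)\,X^n\big(\varepsilon^\mu L_n(0,X,Y)+\varepsilon^{\mu'}X\big).$$
Shrink $T$ so that $\Psi(uw^n,w,1)$ and $L_n(0,w,1)$ are units. Modulo $\varepsilon$, both are functions on $T_1$.

Condition (F1) is clear. Condition (F2) holds at the unmarked crossings because $\nu_q<\mu$. It holds at the marked ones because $\mu<\mu'$, and $L_n(0,X,Y)$ vanishes on $\tilde q_n$ but is a unit on the other $\tilde q_j$.

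The curve $V(\mathcal F)$ contains $o$ and $p=(uw^n:w:1)$. Near $T_0$ these sections lie in its smooth locus, and over $\bar T$ they coincide. So $\mathcal Z=mp+Nn\,o$ satisfies (F3).

Apply Proposition 2.1. At the resulting $A$-point, $\varepsilon$ is a unit. Hence so are $u$ and the coefficient of $X^nY$. Also $\Psi(0,0,1)\equiv\Psi(uw^n,w,1)\pmod w$ is a unit. Rescaling $W$ by $u$ gives the lemma. ∎

### 5.2. Two equations over $A$

Put $R_A=A[x,y,z]$ and $I_A=IR_A$. By flatness $x$ is a nonzerodivisor modulo $I_A$, and $(R_A/I_A)_x=K[x^{\pm1}]$. So $I_A$ is prime. Define
$$F=x^{-n}\Phi(x^d,xy,z)=x\Psi(x^d,xy,z)+y^n(\alpha xy+\beta z).$$
On $V$ we have $(x^d,xy,z)=z\,(w^n,w,1)$, so $F\in I_A$.

**Lemma 5.2.** *There is $G\in R_A$ such that $(F,G)$ has height two and cycle $m[I_A]$.*

*Proof.* Let $S=R_A/(F)$. Setting $X/W=y/x^n$ and $Y/W=z/x^d$ identifies $S_x$ with $\mathcal O(D\setminus V(W))[x^{\pm1}]$. This is a domain, smooth over $A$.

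The locus $x=0$ in $\operatorname{Spec}S$ has two components, $E_1=V(x,y)$ and $E_2=V(x,z)$. On $E_1$ we have $\partial F/\partial x=\Psi(0,0,1)z^n$, and on $E_2$ we have $\partial F/\partial z=\beta y^n$. So the hypersurface $S$ is regular outside $V(x,y,z)$, which has codimension two. Hence $S$ is a normal domain.

On $D$ we have $\operatorname{div}W=n\,o+o'$, where $o'=(0:\beta:-\alpha)$.

- Along $E_1$, $y$ is a uniformizer and $x$ has order $n$. The function $W/Y$ vanishes there, and the uniformizer $X/Y=xy/z$ at $o$ has order $d$. So $\operatorname{ord}_{E_1}=d\operatorname{ord}_o$ on the function field of $D$.
- Along $E_2$, $x$ is a uniformizer. The function $Y/X$ is regular there, and the uniformizer $W/X=x^n/y$ at $o'$ has order $n$. So $\operatorname{ord}_{E_2}=n\operatorname{ord}_{o'}$ on that field.

By Lemma 5.1, some rational function $\theta$ on $D$ has divisor $mp-Nn^2o-Nd\,o'$. Then $G=x^{Ndn}\theta$ has order zero along both $E_1$ and $E_2$. The preimage of $p$ in $\operatorname{Spec}S_x$ is defined by $I_A$, so $\operatorname{div}G=m[I_A]$. By normality $G\in S$, and we lift it to $R_A$. ∎

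We record two more properties of $F$ and $G$.

Give $w,x,y,z$ the weights $0,1,n,d$. Then $I$ is homogeneous, and $F$ has weight $dn+1$. Let $U$ be the finite free $k[w]$-module of elements of $I$ of that weight, so that $F\in A\otimes_{k[w]} U$. The part of $R/I$ of weight $n^2$ is $k[w]y^n$. Hence there is a $k[w]$-linear map $\partial:U\to k[w]$ with
$$\partial h/\partial z\equiv\partial(h)\,y^n\pmod I.$$
It is surjective, because $\partial(xz^n-y^nz)=n-1$.

Every monomial in $x,y,z$ of weight $dn+1$ is congruent modulo $I$ to $w^jxz^n$ for some $j\ge0$. We have $j=0$ only for $xz^n$ and $y^nz$, whose coefficients in $F$ are $\Psi(0,0,1)$ and $\beta$. So modulo $w$ we get $\beta\equiv-\Psi(0,0,1)$ and $\partial(F)\equiv(n-1)\Psi(0,0,1)$. Thus $\partial(F)$ is a unit. After dividing $F$ by it, we can write
$$F=F_0+\sum_{i\ge1}\lambda_iF_i,\qquad \frac{\partial F_0}{\partial z}\equiv y^n,\quad \frac{\partial F_i}{\partial z}\equiv0\pmod I\quad(i\ge1), \tag{4}$$
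with $\lambda_i\in A$ and all $F_i\in I$.

At points of $V(I_A)$ with $x\ne0$, the functions $w$ and $y$ are units and $I_A=(\xi,\zeta)$. By (4), at these points $I_A=(F,\xi)$, and hence $(F,G)=(F,\xi^m)$. So both $G$ and $\xi^m$ generate the free $K[x^{\pm1}]$-module
$$\big(((F)+I_A^m)/((F)+I_A^{m+1})\big)_x .$$
Their ratio lies in $A^\times w^{\mathbb Z}x^{\mathbb Z}$. Multiplying $G$ by a unit of $A$ and clearing denominators gives
$$x^aG\equiv vF+\rho\,\xi^m\pmod{I_A^{m+1}}. \tag{5}$$
Here $a\ge0$, $v\in R_A$, and $\rho\in R$ has no zero on $V\setminus V(x)$.

### 5.3. Passing to polynomials

The coefficients of $F$ and $G$ are algebraic functions of $w$. We realize the curve on which they are defined as a closed curve in the $(w,x)$-plane.

**Lemma 5.3.** *Every finite subset of $A$ lies in a $k[w]$-subalgebra $B\cong k[w,x]/(P)$ that is étale over $k[w]$, with $P\equiv x\pmod{w^d}$.*

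*Proof.* Choose $h\in A$, integral over $k[w]$, that generates the same extension of $k(w)$ as the given elements. Let $Q(w,x)$ be its monic minimal polynomial. Write $(\partial Q/\partial x)(w,h)=w^bu$ with $u\in A^\times$, and put $l=b+d$.

Choose $\pi\in k[w]$ with $\pi u\equiv1\pmod{w^d}$, and with enough roots that $k[w,h][1/w\pi]$ is étale over $k[w]$ and contains the given elements. Choose $c\in k[w]$ with $c\equiv h\pmod{w^{l+d}}$ and with $Q(\omega,c(\omega))\ne0$ at each root $\omega$ of $\pi$. Put
$$P=w^{-l-b}\,Q(w,\,c+w^l\pi x).$$
Taylor expansion at $h$ shows that $P\in x+w^dk[[w]][x]$. In particular $P$ is a polynomial.

In $B=k[w,x]/(P)$, the element $w$ is a nonzerodivisor and $\pi$ is a unit. We have $B[1/w]=k[w,h][1/w\pi]$ and $B/wB=k$. So $B$ is a domain, étale over $k[w]$. It embeds in $A$ by $x\mapsto(h-c)/(w^l\pi)$. Since $B\cap wA=wB$, we have $B=B[1/w]\cap A$, which contains the given elements. ∎

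*Proof of Theorem C.* Choose $B$ as in Lemma 5.3 so that (4), (5) and $\sqrt{(F,G)}=IR_B$ hold in $R_B=B\otimes_{k[w]}R$. This is possible because these statements involve only finitely many coefficients. As before, $IR_B$ is prime and does not contain $x$. By (4) and (5), the cycle of $(F,G)$ is $m[IR_B]$.

**A change of variables.** Define a $k[w]$-algebra endomorphism $\psi$ of $R$ by
$$x\mapsto P,\qquad y\mapsto y+\frac{P^n-x^n}{w^{n-1}},\qquad z\mapsto z+\frac{P^d-x^d}{w^n}.$$
It fixes $\xi$ and $\zeta$, so $\psi(I)\subset I$. Its Jacobian is $\partial P/\partial x$, so it is étale along $V(P)$.

Since $B$ is étale over $k[w]$, the isomorphism $B\to k[w,x]/(P)$ lifts uniquely to a $k[w]$-algebra map $\iota$ from $B$ to the $P$-adic completion of $k[w,x]$. Choose $\tilde\lambda_i\in k[w,x]$ congruent to $\iota(\lambda_i)$ modulo $P^{a+1}$. Put
$$f=\psi(F_0)+\sum_{i\ge1}\tilde\lambda_i\,\psi(F_i)\in I,\qquad J=J_{m[I]}(f).$$
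We show that $J$ is a local complete intersection whose conormal module has trivial determinant.

**Points of $V$ with $P\ne0$.** Here $w\ne0$, since $w=0$ forces $x=0$ on $V$ and hence $P=0$. By (4),
$$\partial f/\partial z\equiv\psi(y)^n\equiv(P^n/w^{n-1})^n\pmod I,$$
which is a unit. So locally $I=(f,\xi)$ and $J=(f,\xi^m)$.

**Points of $V$ with $P=0$.** Let $\widehat R$ be the completed local ring at such a closed point. Together, $\iota$ and $\psi$ give a map $R_B\to\widehat R$, which we write $h\mapsto\hat h$. Both $R\to R_B$ and $\psi$ are étale here, so this map identifies $\widehat R$ with a completed local ring of $R_B$.

The extension of $IR_B$ to $\widehat R$ is $I\widehat R$, because by flatness both equal $(\xi,\zeta):w^\infty$. Also $\hat x=P$. So $\widehat F,\widehat G,P$ is a regular sequence, and the cycle of $(\widehat F,\widehat G)$ is $m$ times that of $I\widehat R$.

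By construction, $f=\widehat F+P^{a+1}h$ for some $h\in\widehat R$. Put $g=\widehat G+P\hat vh$. Then $(f,g,P)=(\widehat F,\widehat G,P)$, and (5) gives
$$P^ag\equiv\hat vf+\psi(\rho)\,\xi^m\pmod{I^{m+1}\widehat R}. \tag{6}$$
Hence $g\in J\widehat R$, and Lemma 4.2 gives $J\widehat R=(f,g)$.

**The determinant.** We have shown that $J$ is a local complete intersection, and that $f$ belongs to a generating pair at every point of $V$. So the restriction of $\det(J/J^2)$ to $V$ is the line bundle
$$\mathcal L=J/(fR+IJ).$$
The class of $\psi(\rho)\xi^m$ generates the submodule $P^a\mathcal L$. Where $P\ne0$, this holds because $\psi(\rho)$ has no zero there. Where $P=0$, it follows from (6), since $g$ generates $\mathcal L\otimes\widehat R$ and $I^{m+1}\subset IJ$. Hence $\mathcal L\cong P^a\mathcal L$ is trivial.

By Serre's construction, $J$ is a quotient of a projective $R$-module of rank two. This module is free by the Quillen–Suslin theorem. So $J$ is generated by two elements. Since $\sqrt J=I$ has height two, $\operatorname{ara}I=2$. ∎

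## References

[AF] A. Asok and J. Fasel, *A cohomological classification of vector bundles on smooth affine threefolds*, Duke Math. J. 163 (2014), 2561–2601.

[Br] H. Bresinsky, *Monomial space curves in $\mathbb A^3$ as set-theoretic complete intersections*, Proc. Amer. Math. Soc. 75 (1979), 23–24.

[CN] R. C. Cowsik and M. V. Nori, *Affine curves in characteristic $p$ are set theoretic complete intersections*, Invent. Math. 45 (1978), 111–114.

[EE] D. Eisenbud and E. G. Evans, *Every algebraic set in $n$-space is the intersection of $n$ hypersurfaces*, Invent. Math. 19 (1973), 107–112.

[EH] D. Eisenbud and J. Harris, *Limit linear series: basic theory*, Invent. Math. 85 (1986), 337–371.

[FP] G. Farkas and R. Pandharipande, *The moduli space of twisted canonical divisors*, J. Inst. Math. Jussieu 17 (2018), 615–672.

[Fe] D. Ferrand, *Courbes gauches et fibrés de rang 2*, C. R. Acad. Sci. Paris 281 (1975), 345–347.

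[GP] L. González and F. Planas-Vilanova, *Explicit minimal generating sets of a family of prime ideals with unbounded minimal number of generators in a three-dimensional power series ring*, arXiv:2604.00638.

[Ha] R. Hartshorne, *Complete intersections in characteristic $p>0$*, Amer. J. Math. 101 (1979), 380–383.

[HH] M. Hellus and R. Hübl, *A result on Macaulay's curve*, arXiv:1312.7661.

[HP] R. Hartshorne and C. Polini, *Quasi-cyclic modules and coregular sequences*, arXiv:1907.05472.

[JPSW] J. Jeffries, V. Pandey, A. K. Singh and U. Walther, *The arithmetic rank of determinantal nullcones*, arXiv:2509.20470.

[MK] N. Mohan Kumar, *On two conjectures about polynomial rings*, Invent. Math. 46 (1978), 225–236.

[Mo] T. T. Moh, *A result on the set-theoretic complete intersection problem*, Proc. Amer. Math. Soc. 86 (1982), 19–20.

[Se] J.-P. Serre, *Sur les modules projectifs*, Séminaire Dubreil–Pisot 14 (1960/61), exposé 2.

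[St] U. Storch, *Bemerkung zu einem Satz von M. Kneser*, Arch. Math. 23 (1972), 403–404.

[Sz] L. Szpiro, *Lectures on equations defining space curves*, Tata Institute of Fundamental Research, 1979.

[Th] A. Thoma, *Monomial space curves in $\mathbb P^3_k$ as binomial set theoretic complete intersections*, Proc. Amer. Math. Soc. 107 (1989), 55–61.
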